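\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[small]{titlesec}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\title{Large equilateral sets in every normed space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set of points in a normed space is \emph{equilateral} if all its non-zero distances are equal.
Petty conjectured in 1971 that every $d$-dimensional normed space contains such a set with $d+1$ points.
The best published bound that holds for all norms is $\exp(\Omega(\sqrt{\log d}))$, due to Swanepoel and Villa.

We show that every $d$-dimensional normed space contains an equilateral set of $\Omega(d^{1/4}/\sqrt{\log d})$ points, so the guaranteed size is polynomial in the dimension.
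More generally, every metric space on $k$ points that is close enough to equilateral embeds isometrically in every normed space of dimension at least $Ck^4\log^2k$.
The proof compares the volumes of common neighbourhoods of cliques.
\end{abstract}

\section{Introduction and our results}

Let $X=(\bR^d,\norm{\cdot})$ be a normed space.
A subset of $X$ is \emph{equilateral} if any two of its points are at distance $1$.
We write $e(X)$ for the largest size of such a set, and $e(d)$ for the minimum of $e(X)$ over all $d$-dimensional spaces $X$.
Euclidean space shows that $e(d)\le d+1$, and Petty~\cite{Petty} conjectured that equality holds.

This paper is about the order of growth of $e(d)$.
We prove that it is polynomial, and we show that the distances may even be prescribed within a small interval.
At the end we apply this to packings of translates of a convex body.

\subsection{Our results on equilateral sets}

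Petty's conjecture was proved for $d\le3$ by Petty~\cite{Petty}, for $d=4$ by Makeev~\cite{Makeev}, and for $d=5$ in a recent preprint of Yang~\cite{Yang}.
It also holds for spaces close to $\ell_2^d$~\cite{Brass,Dekster}, for spaces close to $\ell_\infty^d$~\cite{SV}, and for permutation-invariant norms~\cite{Kobos}.
The survey~\cite{Survey} describes further special cases.

Much less is known about general norms.
Brass~\cite{Brass} and Dekster~\cite{Dekster} used Dvoretzky's theorem to obtain $e(d)\ge\Omega((\log d)^{1/3})$.
Swanepoel and Villa~\cite{SV} replaced Dvoretzky's theorem by a theorem of Alon and Milman~\cite{AM} and obtained
\[
e(d)\ge\exp\bigl(\Omega(\sqrt{\log d})\bigr).
\]
This is still the best bound in the literature; see~\cite{ABD}.
These proofs perturb a simplex inside a subspace that is close to $\ell_2^m$ or $\ell_\infty^m$, so they are limited by the dimension of that subspace.
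Our first result shows that $\log e(d)=\Theta(\log d)$.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that every normed space of dimension $d\ge2$ contains an equilateral set with at least $c\,d^{1/4}/\sqrt{\log d}$ points.
\end{theorem}

This settles whether $e(d)$ grows polynomially.
It does not prove Petty's conjecture, and we do not know whether $e(d)$ is linear.
We derive Theorem~\ref{thm:main} from the following stronger statement.

\begin{theorem}\label{thm:metric}
There is a constant $C$ with the following property.
If $k\ge3$ and $d\ge Ck^4\log^2k$, then every metric space on $k$ points with all non-zero distances in $[1,1+1/(Ck^3)]$ embeds isometrically in every $d$-dimensional normed space.
\end{theorem}

\subsection{Our result on common neighbourhoods}

Common neighbourhoods of cliques were used by Balko, P\'or, Scheucher, Swanepoel, and Valtr~\cite{BPSSV} to bound the size of an almost-equidistant set in Euclidean space.
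They fix a clique of $j$ points in the unit-distance graph and pass to its common neighbourhood.
This neighbourhood lies on a sphere of squared radius $\frac12+\frac1{2j}$.
They then weigh the small excess $\frac1{2j}$ against the dimension, using the fact that the rank of a symmetric matrix is at least its squared trace divided by the sum of its squared entries.

We also pass to common neighbourhoods, but in an arbitrary norm, and we compare their volumes.
A $d$-dimensional Euclidean ball of squared radius $\frac12+\frac1{2j}$ loses a factor of about $\exp(d/(2j^2))$ in volume when $j$ increases by one.
We show that common neighbourhoods shrink at a comparable rate in every norm.

Let $K$ be the closed unit ball of $X$.
From now on, a \emph{$j$-clique} is a tuple $(y_1,\dots,y_j)\in X^j$ with $\norm{y_a-y_b}\le1$ for all $a,b$.
Its \emph{common neighbourhood} in a convex body $D$ is $D\cap\bigcap_a(y_a+K)$.
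The $j$-cliques with all points in $D$ form a convex body $W_j(D)\subseteq D^j$, whose volume we denote by $Z_j(D)$.
Thus $Z_j(D)/Z_{j-1}(D)$ is the average volume of the common neighbourhood of a $(j-1)$-clique in $D$.
Throughout the paper we fix the constant $L:=\lceil4\eu^{34}\rceil$, which we have not tried to optimise.

\begin{theorem}\label{thm:volume}
Let $k\ge3$, $N:=Lk$, and $d\ge40N^2$.
In every $d$-dimensional normed space there are a convex body $D$ and an integer $j$ with $k<j\le2N$ such that
\[
\frac{Z_j(D)}{Z_{j-1}(D)}<\exp\Bigl(-\frac{d}{40N^2}\Bigr)\cdot\frac{Z_{j-1}(D)}{Z_{j-2}(D)}.
\]
\end{theorem}

By the Cauchy--Schwarz inequality, Theorem~\ref{thm:volume} implies that dropping a single distance constraint greatly enlarges $W_j(D)$.
We show that this cannot happen in a space without $k$ equilateral points.
The device of adjusting a configuration with one parameter for each pair of points comes from~\cite{Brass,Dekster,SV}.
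Unlike those papers, we need neither a special subspace nor a fixed-point theorem.

We write $|A|$ for the volume of a set $A$ in the relevant dimension, or for its size if $A$ is a set of indices, and we put $[n]:=\{1,\dots,n\}$.
A \emph{convex body} is a compact convex set with non-empty interior.
Logarithms are natural.

Theorem~\ref{thm:volume} is proved in Section~\ref{sec:volume}, and Theorems~\ref{thm:main} and~\ref{thm:metric} in Section~\ref{sec:distances}.
Section~\ref{sec:general} treats convex bodies that need not be symmetric.

\section{Common neighbourhoods}\label{sec:volume}

In this section, we first collect some estimates on translates of a convex body.
We then use them to prove Theorem~\ref{thm:volume}.
We rely on the following classical inequalities; see~\cite{Gardner} for the first two.

\begin{itemize}
\item \emph{Brunn--Minkowski.}
Convex bodies $A_1,\dots,A_M\subset\bR^n$ satisfy $|\frac1M\sum_iA_i|\ge\prod_i|A_i|^{1/M}$.
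Moreover, the volume of a section of a convex body by a translate of a fixed subspace is a log-concave function of the translation.

\item \emph{Pr\'ekopa--Leindler.}
If non-negative integrable functions on $\bR^n$ satisfy $h(\frac{s+s'}2)^2\ge f_1(s)f_2(s')$ for all $s,s'$, then $(\int h)^2\ge\int f_1\int f_2$.

\item \emph{Loomis--Whitney}, in the form given in~\cite{BT}.
If $A\subset(\bR^d)^{j+1}$ is a convex body and $A_i$ is its projection that forgets the $i$th point, then $|A|^j\le\prod_{i=1}^{j+1}|A_i|$.

\item \emph{Brascamp--Lieb--Luttinger}~\cite{BLL}.
For non-negative measurable functions $f_i$ on $\bR^d$ and real numbers $a_{il}$, the integral $\int\prod_if_i(\sum_la_{il}x_l)\,dx$ does not decrease when each $f_i$ is replaced by its symmetric decreasing rearrangement.
\end{itemize}

\subsection{Translating random points inside a body}

We begin with a bound on the overlap of a body with its translates.

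\begin{lemma}\label{lem:overlap}
For $d\ge2$ and every convex body $P\subset\bR^d$,
\[
\int_{\bR^d}\Bigl(\frac{|P\cap(P-z)|}{|P|}\Bigr)^L\,dz\le(4/L)^{d/2}\,|P|.
\]
\end{lemma}

\begin{proof}
We have $\int|P\cap(P-z)|^L\,dz=\iint\prod_{i=1}^L1_P(y_i)1_P(y_i+z)\,dy\,dz$.
By the Brascamp--Lieb--Luttinger inequality and scaling, we may assume that $P$ is the Euclidean unit ball.
If $P\cap(P-z)$ is non-empty, it lies in a ball of radius $(1-\norm{z}_2^2/4)^{1/2}$.
The integrand is therefore at most $\exp(-Ld\norm{z}_2^2/8)$, and the integral is at most
\[
\Bigl(\frac{8\pi}{Ld}\Bigr)^{d/2}=\Bigl(\frac8{Ld}\Bigr)^{d/2}\,\Gamma(d/2+1)\,|P|.
\]
It remains to use $\Gamma(x+1)\le x^x$ for $x=d/2\ge1$.
\end{proof}

Let $D$ be a convex body of volume $1$.
For $x=(x_1,\dots,x_j)\in(\bR^d)^j$, we set
\[
P(x):=\bigcap_{i=1}^j(D-x_i)\qquad\text{and}\qquad v(x):=|P(x)|.
\]
So $P(x)$ is the set of translations that put all points of $x$ in $D$.
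Let $\mu_j$ be the expected value of $v(x)$ for a uniformly random $x\in D^j$.
Clearly, $\mu_j$ is non-increasing in $j$.

The next lemma describes how fast $\mu_j$ decreases, and shows that $v(x)$ is rarely far from it.
In its proof, the set $Y$ is a higher-order difference body in the sense of Schneider~\cite{Schneider}, and the bound on $|Y|$ is a reverse H\"older inequality of the type studied by Borell~\cite{Borell}.

\begin{lemma}\label{lem:translations}
Let $d,j\ge2$ and let $x$ be uniformly distributed in $D^j$. Then
\begin{enumerate}
\item[(i)] $\mu_{2j}\ge2^{-d}\mu_j$ and $\mu_{Lj}\le(4/L)^{d/2}\mu_j$;
\item[(ii)] $\eu^{-3d}\mu_j\le v(x)\le\eu^d\mu_j$ with probability at least $1-2\eu^{-d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g(z):=|D\cap(D-z)|$.
By Fubini's theorem, $\mu_j=\int g^j$.
The function $g$ is log-concave and $g(0)=1$, so $g(z/2)^2\ge g(z)$.
Hence $\mu_{2j}=2^{-d}\int g(z/2)^{2j}\,dz\ge2^{-d}\mu_j$.

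We now write $x=(u,u+s_2,\dots,u+s_j)$, and we put $s:=(s_2,\dots,s_j)$, $Q_s:=P(0,s_2,\dots,s_j)$, and $\varphi(s):=|Q_s|$.
Then $x\in D^j$ if and only if $u\in Q_s$.
Consequently, $\varphi$ is the probability density of $s$.
Also $v(x)=\varphi(s)$, and so $\mu_j=\int\varphi^2$.
Computing the volume of the set of $x$ such that both $x$ and its translate by $z$ lie in $D^j$, we obtain
\[
g(z)^j=\int_{\varphi>0}\frac{|Q_s\cap(Q_s-z)|}{|Q_s|}\,\varphi(s)\,ds.
\]
We raise this to the power $L$, apply Jensen's inequality, and integrate over $z$.
Lemma~\ref{lem:overlap} then gives $\mu_{Lj}\le(4/L)^{d/2}\int\varphi^2$, which completes (i).

By Markov's inequality, $v(x)>\eu^d\mu_j$ has probability at most $\eu^{-d}$.
For the lower tail, let $Y:=\{s: Q_s\neq\emptyset\}$.
If $s,s'\in Y$, then $Q_{(s+s')/2}\supseteq\frac12Q_s+\frac12Q_{s'}$ by convexity.
Therefore
\[
\varphi\Bigl(\frac{s+s'}2\Bigr)^2\ge1_Y(s)\cdot4^{-d}\varphi(s')^2
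\]
for all $s,s'$, and the Pr\'ekopa--Leindler inequality yields $|Y|\le4^d/\mu_j$.
The probability that $v(x)<a$ equals $\int_{\varphi<a}\varphi\le a|Y|$.
For $a=\eu^{-3d}\mu_j$ this is at most $4^d\eu^{-3d}\le\eu^{-d}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:volume}}

Let $k$, $N$, and $d$ be as in the theorem.
For a convex body $D$, we define
\[
F_j(D):=\log Z_j(D),\qquad\delta_j(D):=F_j(D)-F_{j-1}(D),\qquad\Phi(D):=F_N(D)-2F_k(D).
\]
We will study a body that almost maximises $\Phi$.
We have the trivial bounds $F_j(D)\le j\log|D|$ and, for $j\ge2$, $\delta_j(D)\le\log|K|$.
The Loomis--Whitney inequality gives $Z_{j+1}(D)^j\le Z_j(D)^{j+1}$.
In other words,
\begin{equation}\label{eq:LW}
F_j(D)/j\ \text{ is non-increasing in $j$},\qquad\text{and}\qquad F_j(D)\ge j\,\delta_{j+1}(D).
\end{equation}
The first statement implies $F_k\ge\frac{k}{N-k}(F_N-F_k)$, so
\[
\Phi(D)\le\frac{N-2k}{N-k}\bigl(F_N(D)-F_k(D)\bigr)\le(N-2k)\log|K|.
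\]
In particular, the supremum $\Phi^*$ of $\Phi$ over all convex bodies is finite.

If every tuple in $D$ is a clique, then $\Phi(D)=(N-2k)\log|D|$.
The following lemma says that we can do noticeably better than this value as soon as cliques are not too rare in $D$.
The reason is that a translate of a clique is a clique.
A slightly larger body has room for many translates of each $N$-clique of $D$, but it cannot have many more $k$-tuples than $D$.

\begin{lemma}\label{lem:enlarge}
Let $n:=N+2k$, and let $D$ be a convex body with $Z_n(D)\ge\eu^{-d/2}|D|^n$.
Then $\Phi^*\ge(N-2k)\log|D|+d$.
\end{lemma}

\begin{proof}
Multiplying the measure on $\bR^d$ by a constant changes both sides of the conclusion equally and does not affect the assumption.
We may thus assume that $|D|=1$.
Put
\[
\tau:=5d/k,\qquad v^-:=\eu^{-4d}\mu_k,\qquad v^+:=\eu^{-16d}\mu_k.
\]
For $y\in D^n$ and $J\subseteq[n]$, let $y_J:=(y_i)_{i\in J}$.
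We call $y$ \emph{regular} if
\[
\eu^{-3d}\mu_{|J|}\le v(y_J)\le\eu^d\mu_{|J|}\qquad\text{whenever }|J|\ge k.
\]
Since $d\ge4n$, Lemma~\ref{lem:translations}(ii) shows that the tuples that are not regular have volume at most $2^{n+1}\eu^{-d}\le\frac12\eu^{-d/2}$.
So the regular $n$-cliques have volume at least $\frac12\eu^{-d/2}$.
By Lemma~\ref{lem:translations}(i) and the choice of $L$, every regular $y$ satisfies
\begin{equation}\label{eq:regular}
v(y_J)\ge v^-\ \text{ if }k\le|J|\le2k,\qquad\quad v(y_J)\le v^+\ \text{ if }|J|\ge N.
\end{equation}

Given a regular $n$-clique $y$, we start with $J=[k]$.
As long as there is an index $i$ with $v(y_{J\cup\{i\}})<\eu^{-\tau}v(y_J)$, we add it to $J$.
After $k$ additions we would have $v(y_J)<\eu^{-k\tau}\eu^d\mu_k=v^-$, contrary to~\eqref{eq:regular}.
Hence the process stops with $|J|<2k$.
Some set $J$, say of size $m$, is obtained for a set of regular cliques of volume at least $2^{-n-1}\eu^{-d/2}\ge\eu^{-d}$.

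For $x\in D^m$ with $v(x)>0$, let
\[
E(x):=\bigl\{w\in\bR^d:\ |P(x)\cap(D-w)|\ge\eu^{-\tau}v(x)\bigr\}.
\]
This set is compact, and it is convex by the Brunn--Minkowski inequality.
Since $\int|P(x)\cap(D-w)|\,dw=v(x)$, we have $|E(x)|\le\eu^\tau$.
If all points of $x$ are translated by $z\in P(x)$, then $v(x)$ is unchanged and $E(x)$ is translated by $z$.

The stopping rule says that $y_i\in E(y_J)$ for every $i$.
We keep the points indexed by $J$ and $N$ fixed further points, and forget the others.
It follows from~\eqref{eq:regular} and $|D|=1$ that the set
\[
V:=\bigl\{(x,w)\in D^m\times D^N:\ v(x)\ge v^-,\ v(x,w)\le v^+,\ w\in W_N(E(x))\bigr\}
\]
has volume at least $\eu^{-d}$.

We now drop the requirement that $w$ lies in $D^N$, and consider
\[
U:=\bigl\{(x,w):\ x\in D^m,\ v(x)>0,\ w\in W_N(E(x))\bigr\}.
\]
The triples $(x,w,z)$ with $(x,w)\in V$ and $z\in P(x)$ have volume at least $|V|v^-$.
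Translating all points of $x$ and $w$ by $z$ is a volume-preserving map on these triples, and it sends each of them to a triple $(x',w',z)$ with $(x',w')\in U$.
Suppose that $(x',w')$ arises from $(x,w)\in V$.
Every $z$ that occurs with $(x',w')$ satisfies $-z\in P(x',w')$, and this set has volume $v(x,w)\le v^+$.
Therefore
\[
|U|\ge|V|\,v^-/v^+\ge\eu^{11d}.
\]
As $|D^m|=1$, there is an $x$ with $Z_N(E(x))\ge\eu^{11d}$.
Then $E(x)$ is a convex body with $F_k(E(x))\le k\tau=5d$, and so $\Phi(E(x))\ge11d-10d=d$.
\end{proof}

We can now prove Theorem~\ref{thm:volume}.
Put $\eta:=d/(40N)$, so that $\eta\ge N$.
Suppose for contradiction that
\begin{equation}\label{eq:convex}
\delta_j(D)\ge\delta_{j-1}(D)-\eta/N\qquad\text{for every convex body $D$ and all $k<j\le2N$.}
\end{equation}
Fix a convex body $D$ with $\Phi(D)\ge\Phi^*-1$, and let $\sigma:=\delta_{k+1}(D)$.
By~\eqref{eq:LW} and~\eqref{eq:convex},
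\begin{equation}\label{eq:sigma}
F_k(D)\ge k\sigma\qquad\text{and}\qquad\delta_j(D)\ge\sigma-\eta\quad\text{for }k<j\le N+1.
\end{equation}
Our aim is to find a subset of $D$ to which Lemma~\ref{lem:enlarge} applies.

For $y\in D$, the neighbourhood $D_y:=D\cap(y+K)$ is a convex body, and $Z_{j+1}(D)=\int_DZ_j(D_y)\,dy$.
Each point of a uniformly random element of $W_{N+1}(D)$ has the density
\[
p(y):=Z_N(D_y)/Z_{N+1}(D)\qquad(y\in D).
\]
This density is proportional to the volume of a section of $W_{N+1}(D)$, so it is log-concave and upper semicontinuous.
Let $y$ be a random point with density $p$, and let $t:=\log(2N+2)$.
The random variable $Z_k(D_y)/(p(y)Z_{k+1}(D))$ has expectation $1$.
By Markov's inequality, with probability at least $1-\eu^{-t}$ we have
\[
F_k(D_y)\le F_{k+1}(D)+\log p(y)+t.
\]
We always have $F_N(D_y)=F_{N+1}(D)+\log p(y)$.
For such $y$, it follows that
\[
\Phi(D)+1\ge\Phi(D_y)\ge F_{N+1}(D)-2F_{k+1}(D)-\log p(y)-2t.
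\]
Rearranging, and using~\eqref{eq:sigma} and $2t+1\le\eta$, we get
\[
-\log p(y)\le2\delta_{k+1}(D)-\delta_{N+1}(D)+2t+1\le\sigma+2\eta.
\]

Let $D':=\{y\in D: p(y)\ge\eu^{-\sigma-2\eta}\}$.
By the union bound, all points of a random element of $W_{N+1}(D)$ lie in $D'$ with probability at least $\frac12$.
Thus $D'$ is a convex body.
Writing $\zeta:=\log|D'|$ and using $\int p=1$, we have
\begin{equation}\label{eq:trim}
\zeta\le\sigma+2\eta\qquad\text{and}\qquad F_{N+1}(D')\ge F_{N+1}(D)-1.
\end{equation}

We first bound $\Phi(D)$ in terms of $\zeta$.
By~\eqref{eq:sigma} and~\eqref{eq:trim}, we have $F_k(D)\ge k(\zeta-2\eta)$ and
\[
F_N(D)=F_{N+1}(D)-\delta_{N+1}(D)\le(N+1)\zeta+1-(\zeta-3\eta).
\]
Hence
\begin{equation}\label{eq:Phi}
\Phi(D)\le(N-2k)\zeta+8k\eta.
\end{equation}

Next we verify the assumption of Lemma~\ref{lem:enlarge} for $D'$.
Again by~\eqref{eq:sigma} and~\eqref{eq:trim},
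\[
F_{N+1}(D')\ge(N+1)(\sigma-\eta)-1\ge(N+1)(\zeta-4\eta).
\]
Since $F_k(D')\le k\zeta$ and $N+1\le2(N+1-k)$, the average of $\delta_j(D')$ over $k<j\le N+1$ is at least $\zeta-8\eta$.
We apply~\eqref{eq:convex} to $D'$, starting from an index at which this average is reached or exceeded.
This gives $\delta_i(D')\ge\zeta-10\eta$ for $N+1<i\le n$, where $n=N+2k\le2N$.
Therefore
\[
F_n(D')\ge n(\zeta-10\eta)\ge n\zeta-d/2.
\]

Lemma~\ref{lem:enlarge} and~\eqref{eq:Phi} now give
\[
(N-2k)\zeta+d\le\Phi^*\le(N-2k)\zeta+8k\eta+1.
\]
This is impossible, since $8k\eta+1=d/(5L)+1<d$.
The proof of Theorem~\ref{thm:volume} is complete.

\section{Prescribed distances}\label{sec:distances}

In this section, we deduce Theorem~\ref{thm:metric} from Theorem~\ref{thm:volume}, and then Theorem~\ref{thm:main}.

\subsection{Proof of Theorem~\ref{thm:metric}}

Let $k\ge3$ and $M:=\binom k2$.
The letters $\alpha$ and $\beta$ range over the $2$-element subsets of $[k]$.
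For $\alpha=\{a,b\}$ and a tuple $y$ of at least $k$ points, we write $\ell_\alpha(y):=\norm{y_a-y_b}$.
Each $\ell_\alpha$ is a convex function.
Fix $\eps\in(0,1)$ and numbers $r_\alpha\in[1,1+\eps]$.
We say that $r$ is \emph{realisable} if some $y\in X^k$ satisfies $\ell_\alpha(y)=r_\alpha$ for all $\alpha$.

The first lemma produces exact distances from inequalities.

\begin{lemma}\label{lem:exact}
For each $\beta$, let $y^\beta\in X^k$ satisfy $\ell_\alpha(y^\beta)\le1$ for all $\alpha\ne\beta$.
If the average $\bar y:=\frac1M\sum_\beta y^\beta$ satisfies $\ell_\alpha(\bar y)>1+\eps$ for all $\alpha$, then $r$ is realisable.
\end{lemma}

\begin{proof}
For each $\alpha=\{a,b\}$, choose a functional $f_\alpha$ of norm $1$ on $X$ with $f_\alpha(\bar y_a-\bar y_b)=\ell_\alpha(\bar y)$, and put $\theta_\alpha(y):=f_\alpha(y_a-y_b)$.
Then $\theta_\alpha\le\ell_\alpha$.
The $M\times M$ matrix $H$ with entries $H_{\alpha\beta}:=\theta_\alpha(y^\beta)-r_\alpha$ has non-positive entries off the diagonal and positive row sums.

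Let $u$ be a probability vector, and let $u_\alpha$ be its largest coordinate.
Then $(Hu)_\alpha\ge u_\alpha\sum_\beta H_{\alpha\beta}>0$.
So the convex hull of the columns of $H$ is disjoint from the non-positive orthant.
Separating these two sets, we find numbers $\lambda_\alpha\ge0$ with $\sum_\alpha\lambda_\alpha H_{\alpha\beta}>0$ for every $\beta$.
The linear functional $G:=\sum_\alpha\lambda_\alpha\theta_\alpha$ thus satisfies
\[
G(y^\beta)>\sum_\alpha\lambda_\alpha r_\alpha\qquad\text{for every }\beta.
\]

Let $R:=\{y\in X^k:\ell_\alpha(y)\le r_\alpha\text{ for all }\alpha\}$.
The functional $G$ is invariant under translating all points, and $R$ is compact modulo such translations.
Hence $G$ attains its maximum on $R$ at some $y$, and $G(y)\le\sum_\alpha\lambda_\alpha r_\alpha$.
Suppose that $\ell_\beta(y)<r_\beta$ for some $\beta$.
By convexity, $(1-s)y+sy^\beta$ lies in $R$ for small $s>0$, and it has a larger value of $G$.
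This contradiction shows that $y$ realises $r$.
\end{proof}

The second lemma shows that common neighbourhoods shrink slowly if $r$ is not realisable.

\begin{lemma}\label{lem:slow}
Suppose that $r$ is not realisable, and let $T:=\lceil M\log(1/\eps)\rceil$.
Then every convex body $D$ and every $j\ge k$ satisfy
\[
Z_{j-1}(D)^2\le M^T\,\eu^{2\eps jd}\,Z_j(D)\,Z_{j-2}(D).
\]
\end{lemma}

\begin{proof}
Let $W^\beta$ be the convex body of all $y\in D^j$ in which every two points are at distance at most $1$, except possibly the pair $\beta$.
All the $W^\beta$ have the same volume $Z'$.
Let $\omega(x)$ be the volume of the common neighbourhood in $D$ of a clique $x\in W_{j-2}(D)$.
Then $Z_{j-1}(D)=\int\omega$ and $Z'=\int\omega^2$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
Z_{j-1}(D)^2\le Z'\,Z_{j-2}(D).
\end{equation}
It remains to bound $Z'$.

We define a sequence of convex bodies in $D^j$ by
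\[
A_0:=\frac1M\sum_\beta W^\beta,\qquad A_{s+1}:=\frac1M\sum_\alpha\bigl\{y\in A_s:\ell_\alpha(y)\le1+\eps\bigr\}.
\]
By convexity, $A_{s+1}\subseteq A_s$.
Each $A_s$ is invariant under permutations of the first $k$ points.
By Lemma~\ref{lem:exact}, applied to these $k$ points, every $y\in A_0$ has $\ell_\alpha(y)\le1+\eps$ for some $\alpha$.
The $M$ summands in the definition of $A_{s+1}$ therefore cover $A_s$.
By symmetry they have equal volume, which is at least $|A_s|/M$.
The Brunn--Minkowski inequality now yields $|A_0|\ge Z'$ and $|A_{s+1}|\ge|A_s|/M$, and thus
\[
Z'\le M^T|A_T|.
\]

On $A_0$, every pair of points other than those inside $[k]$ is at distance at most $1$.
The triangle inequality through a third point gives $\ell_\beta\le2$ on $W^\beta$, so $\ell_\alpha\le2$ on $A_0$ for every $\alpha$.
Suppose that $\ell_\alpha\le1+\eps+\rho$ on $A_s$.
One of the $M$ summands of $A_{s+1}$ has $\ell_\alpha\le1+\eps$, and so $\ell_\alpha\le1+\eps+(1-1/M)\rho$ on $A_{s+1}$.
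Since $(1-1/M)^T\le\eps$, all distances on $A_T$ are at most $1+2\eps$.

Finally, we contract $A_T$ by the factor $1/(1+2\eps)$ towards $(x_0,\dots,x_0)$, where $x_0\in D$.
The image lies in $W_j(D)$.
Hence $|A_T|\le(1+2\eps)^{jd}Z_j(D)\le\eu^{2\eps jd}Z_j(D)$, and the lemma follows from~\eqref{eq:CS}.
\end{proof}

To prove Theorem~\ref{thm:metric}, let $N:=Lk$ and $\eps:=1/(320N^3)$.
For $j\le2N$ we have
\[
2\eps jd\le\frac{d}{80N^2}.
\]
Moreover, $\log(1/\eps)=O(\log k)$, and so $T\log M=O(k^2\log^2k)$.
We can therefore choose an absolute constant $C\ge320L^3$ such that $d\ge Ck^4\log^2k$ implies
\[
d\ge40N^2\qquad\text{and}\qquad T\log M\le\frac{d}{80N^2}.
\]
Let $r$ be a metric on $[k]$ with non-zero values in $[1,1+1/(Ck^3)]\subseteq[1,1+\eps]$.
If $r$ were not realisable, Lemma~\ref{lem:slow} would give
\[
Z_{j-1}(D)^2\le\exp\Bigl(\frac{d}{40N^2}\Bigr)Z_j(D)\,Z_{j-2}(D)
\]
for every convex body $D$ and all $k<j\le2N$.
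This contradicts Theorem~\ref{thm:volume}, and Theorem~\ref{thm:metric} follows.

\subsection{Proof of Theorem~\ref{thm:main}}

Let $c:=1/(2C^{1/4})$ and $k:=\lceil c\,d^{1/4}/\sqrt{\log d}\,\rceil$.
The statement is trivial if $k\le2$.
Otherwise $k\le2c\,d^{1/4}/\sqrt{\log d}\le d$, and hence $Ck^4\log^2k\le d$.
We apply Theorem~\ref{thm:metric} to the metric in which all non-zero distances equal $1$.

\section{A more general setting}\label{sec:general}

Let $Q\subset\bR^d$ be a convex body, not necessarily symmetric.
A family of translates of $Q$ with disjoint interiors has a \emph{contact graph}, in which two translates are adjacent if they meet.
When $Q$ is a ball of diameter $1$ in $X$, the complete contact graphs correspond to equilateral sets.
Theorem~\ref{thm:metric} shows that every graph of moderate size occurs, whatever the body.

\begin{proposition}
Let $k\ge3$ and $d\ge Ck^4\log^2k$.
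For every convex body $Q\subset\bR^d$, every graph on $k$ vertices is the contact graph of a packing of translates of $Q$.
In particular, $Q$ has $\Omega(d^{1/4}/\sqrt{\log d})$ pairwise touching translates.
\end{proposition}

\begin{proof}
Consider the norm with unit ball $Q-Q$.
As observed by Minkowski, the translates $x+Q$ and $y+Q$ touch if $\norm{x-y}=1$, and they are disjoint if $\norm{x-y}>1$.
Give adjacent vertices of the graph distance $1$, and all other pairs distance $1+1/(Ck^3)$.
This is a metric, and Theorem~\ref{thm:metric} embeds it isometrically.
\end{proof}

The exponent $1/4$ comes from comparing two quantities.
Theorem~\ref{thm:volume} gives a loss of order $d/k^2$ in the logarithm of the volume, while Lemma~\ref{lem:slow} allows a loss of order $k^2\log^2k$, because it restores the $\binom k2$ constraints one by one.
If the second quantity could be reduced to $O(k^\gamma)$, the same proof would give $e(d)\ge\Omega(d^{1/(2+\gamma)})$.
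A linear bound seems to need a further idea.

\end{document}
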